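\documentclass[10pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Pro}{{\mathbb P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{startheorem}{Theorem \ref{main}*}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{On the optimal exponents in the point-plane incidence theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that $m$ points and $n\leq m$ planes in $\Pro^3$, over any field of characteristic $p$, have
$$O\left((mn)^{\frac34}+km+\frac{mn}{p}\right)$$
incidences, provided that any two of the points lie in at most $k$ of the planes. The last term is omitted if $p=0$. This improves Rudnev's bound $O(m\sqrt n+km)$ and removes its constraints in terms of $p$.

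In characteristic zero we determine the maximum number of incidences up to absolute constants, for all $m$ and $2\leq k\leq n$. In particular, the Euclidean bound $O(m^{4/5}n^{3/5}k^{2/5}+km+n)$ holds over $\C$ with no loss in the exponents.

Over $\F_p$ we show that the Euclidean bound is false by a power of $p$, even after the term $mn/p$ has been added to it. In fact, the exponent $\frac34$ above cannot be lowered even for bounded $k$.
\end{abstract}

\maketitle

\section{Introduction}
We work in projective spaces $\Pro^d$ over a field $\F$ of characteristic $p$, and read $1/p$ as $0$ when $p=0$. Each of $X\ll Y$, $Y\gg X$ and $X=O(Y)$ means that $X\leq CY$ for an absolute constant $C$. Any other dependence of the constant is shown by a subscript or stated in the text.

\medskip
Let $P$ be a set of $m$ points and $\Pi$ a set of $n$ planes in $\Pro^3$, and put
$$I(P,\Pi)=\{(q,\pi)\in P\times\Pi:\,q\in\pi\}.$$
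To beat the bound $mn$ one has to limit the number of planes sharing a line. Our hypothesis, for an integer $k\geq1$, is that
\begin{equation}\label{hyp}
\mbox{any two distinct points of $P$ lie in at most $k$ common planes of $\Pi$.}
\end{equation}
It holds, in particular, when $k$ is the maximum number of collinear planes. The standard estimate over a general field is the following \cite{R}.

\begin{theorem}[Rudnev]\label{rud}
Suppose that $m\geq n$ and at most $k$ planes of $\Pi$ are collinear. If $p>0$, suppose also that $p\neq2$ and $n=O(p^2)$. Then $|I(P,\Pi)|=O(m\sqrt n+km)$.
\end{theorem}

De Zeeuw \cite{dZ} found a short proof, which only needs to exclude lines that are rich in both points and planes. As far as we know, the main term has not been lowered in positive characteristic. Rudnev observed that it cannot be lowered when $n$ is of order $p^2$. At that endpoint, however, $m\sqrt n$ is just $mn/p$, the expected number of incidences for random sets over $\F_p$. See \cite{MST} for related bounds that do not involve the characteristic.

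More is known over $\R$. Edelsbrunner, Guibas and Sharir \cite{EGS}, see also \cite{AS}, proved the case $k=2$ of the estimate
\begin{equation}\label{euc}
|I(P,\Pi)|=O\left(m^{\frac45}n^{\frac35}k^{\frac25}+km+n\right),
\end{equation}
and Brass and Knauer \cite{BK} showed that case to be tight. Basit and Sheffer \cite{BS} obtained \eqref{euc} for general $k$, with an extra factor $O_\epsilon(m^\epsilon)$ in the main term. Elekes and T\'oth \cite{ET} proved the bound $O((mn)^{3/4}+m\sqrt n+n)$ for planes whose points are not concentrated on a line. Over $\C$, Do and Sheffer \cite[Theorem 1.7]{DS} proved the bound $O_{k,\epsilon}(m^{4/5+\epsilon}n^{3/5}+m+n)$.

In two dimensions the gap between $\R$ and other fields has recently been closed by Lewko \cite[Theorem 1]{L} and, for prime fields, independently by Miao and Xie \cite{MX}.

\begin{theorem}[Lewko]\label{lew}
For any field $\F$, the number of incidences between $m$ points and $n$ lines in $\F^2$ is at most
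$$3(mn)^{\frac23}+m+n+\frac{2mn}{p}.$$
\end{theorem}

Thus the Szemer\'edi--Trotter theorem \cite{ST} survives in every field once the random term is added. A version of the Guth--Katz bound for rich points of lines in $\F^3$ has since been proved in \cite{PSTX}. It is natural to expect that \eqref{euc}, with $mn/p$ added, holds in every field too. We show that this is true in characteristic zero and false in positive characteristic, and we find the exponent that holds universally.

\section{Main results}
Our first result improves Theorem \ref{rud} over every field.

\begin{theorem}\label{main}
Let $P,\Pi$ be sets of $m$ points and $n$ planes in $\Pro^3$ satisfying \eqref{hyp}. If $m\geq n$, then
\begin{equation}\label{est}
|I(P,\Pi)|=O\left((mn)^{\frac34}+km+\frac{mn}{p}\right).
\end{equation}
For arbitrary $m,n$,
\begin{equation}\label{estall}
|I(P,\Pi)|=O\left((mn)^{\frac34}+(mn)^{\frac23}k^{\frac13}+km+n+\frac{mn}{p}\right).
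\end{equation}
\end{theorem}

In the range of Theorem \ref{rud}, estimate \eqref{est} divides the main term $m\sqrt n$ by the smaller of $(m/n)^{1/4}$ and $p/\sqrt n$. In Section \ref{tight} we show that \eqref{est} is attained, up to a constant, whenever
\begin{equation}\label{range}
n\leq m\leq p^3,\qquad n\leq p^2,\qquad \max\left\{2,(n^3/m)^{\frac18}\right\}\leq k\leq n.
\end{equation}
This leaves the question of small $k$, and there the answer depends on the characteristic.

\begin{theorem}\label{zero}
Let $\F$ have characteristic zero. Under hypothesis \eqref{hyp} the estimate \eqref{euc} holds, and
\begin{equation}\label{exact}
|I(P,\Pi)|=O\left(\min\left\{m^{\frac45}n^{\frac35}k^{\frac25},\,(mn)^{\frac34}\right\}+(mn)^{\frac23}k^{\frac13}+km+n\right).
\end{equation}
For all $m\geq1$ and $2\leq k\leq n$, this bound is attained up to an absolute constant by at most $m$ points and at most $n$ planes, defined over $\Q$ and satisfying \eqref{hyp}.
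\end{theorem}

For $m=n$, for instance, the maximum has order $\min\{n^{7/5}k^{2/5},n^{3/2}\}+kn$. Compared with \cite{BS} and \cite{DS}, Theorem \ref{zero} removes the factor $m^\epsilon$ and gives the correct dependence on $k$ over $\C$.

\begin{theorem}\label{counter}
Let $1<\alpha<3$, $1<\beta<2$ and $\alpha+\beta<4$. There are constants $k$ and $\delta>0$, depending only on $\alpha,\beta$, with the following property. For every sufficiently large prime $p$ there exist a set $P$ of at most $p^\alpha$ points and a set $\Pi$ of at most $p^\beta$ planes over $\F_p$, such that no line in $\Pro^3$ lies in more than $k$ planes of $\Pi$ and
$$|I(P,\Pi)|\geq p^{\alpha+\beta-1+\delta}.$$
If $\alpha<2$, one can also ensure that no line contains more than $k$ points of $P$.
\end{theorem}

Take $\alpha=\beta=\frac53$. Then \eqref{euc}, with $mn/p$ added, would give $O(p^{7/3})$ incidences, while there are $p^{7/3+\delta}$. Next, take $\alpha+\beta$ close to $4$. It follows that there is no $\epsilon>0$ for which the bound
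$$O_k\left((mn)^{\frac34-\epsilon}+m+n+\frac{mn}{p}\right)$$
holds for all $k$. This remains so if one restricts to $m=n\leq p^2$ and allows only $k$ collinear points and $k$ collinear planes. The condition $\alpha+\beta<4$ in Theorem \ref{counter} is necessary, by \eqref{estall}.

\begin{remark}
Two things are not settled here. First, in positive characteristic we do not determine the maximum for each individual $m,n,p$ when $k<(n^3/m)^{1/8}$. In particular, for $m=n$ the main term in \eqref{est} is still $n^{3/2}$, and Theorem \ref{counter} does not rule out \eqref{euc} for sets smaller than some small power of $p$. Second, the examples of Section \ref{tight} contain many parallel planes. They are extremal under \eqref{hyp}, but not necessarily under the stricter requirement that no projective line lie in more than $k$ planes. The examples of Theorem \ref{counter} do meet the stricter requirement.
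\end{remark}

As an application, Corollary \ref{dots} shows that $N$ pairwise non-proportional vectors in $\F^3$, with $O(N^{2/3})$ in any two-dimensional subspace, determine $\gg\min\{N^{2/3},p\}$ dot products.

\medskip
Let us outline the proofs. For Theorem \ref{main} we follow the scheme of Elekes and T\'oth \cite{ET} in dual form, with Theorem \ref{lew} as the essential input. We count triples made of a point and two planes through it, from below by a Beck-type lemma and from above one plane at a time. In positive characteristic, $r$ planes through a point may meet mostly along lines of multiplicity $r/p$. We carry these multiplicities as weights, and their cost turns out to be absorbed by $mn/p$.

For Theorem \ref{zero} we replace polynomial partitioning by linear algebra. A \emph{cell} is a minimal set of points on which polynomials of degree $D$ have few degrees of freedom. Minimality forces the plane sections of a cell to have small Hilbert function. It is also exactly the condition needed to put the evaluation vectors in isotropic position, in the sense of Barthe \cite{Ba} and Forster \cite{Fo}. Squared inner products then take over the role of pairs of nearby points. Rescaling arguments of this kind were brought into complex incidence geometry by Barak, Dvir, Wigderson and Yehudayoff \cite{BDWY}, and were combined with the Veronese map by Dvir and Gopi \cite{DG}.

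For Theorem \ref{counter} we start with integer points and hyperplanes in a large dimension $d$. We pair them by an integer matrix that is nonsingular, has small entries, and has rank four modulo $p$. The reduced configuration lives in $\Pro^3$ and keeps all the integer incidences, while its lines are only about as rich as those of a random set.

\section{Geometric set-up}
\subsection{Background}
In the next two lemmas $\F$ is algebraically closed. Any finite configuration in $\Pro^2$ then fits in an affine chart, so Theorem \ref{lew} applies to it.

\begin{lemma}\label{weights}
Let finitely many points of $\Pro^2$ carry positive integer weights, each at most $w$, with sum at most $W$. Their weighted number of incidences with $b$ lines is at most
$$3w^{\frac13}(Wb)^{\frac23}+W+wb+\frac{2Wb}{p}.$$
The same holds with the roles of points and lines exchanged.
\end{lemma}

\begin{proof}
For each integer $1\leq j\leq w$ apply Theorem \ref{lew} to the set $X_j$ of points of weight at least $j$, and add up. One has $\sum|X_j|\leq W$, hence $\sum|X_j|^{2/3}\leq w^{1/3}W^{2/3}$ by H\"older's inequality. The last claim follows by duality.
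\end{proof}

The following is Beck's argument \cite{Be}, with the characteristic taken into account.

\begin{lemma}\label{beck}
There are absolute constants $c_1>0$ and $C_1\geq4$ with the following property. Let $X\subset\Pro^2$ consist of $a\geq1$ points, with at most $c_1a$ on any line. Then at least $a^2/2$ ordered pairs of distinct points of $X$ span a line containing at most $C_1(1+a/p)$ points of $X$.
\end{lemma}

\begin{proof}
Put $\mu_0=C_1(1+a/p)$. For $\mu\geq\mu_0$, let $L$ be the number of lines containing at least $\mu$ points of $X$. Since $1+2a/p\leq\mu/2$, Theorem \ref{lew} gives $\mu L/2\leq3(aL)^{2/3}+a$. Hence $L\ll a^2/\mu^3+a/\mu$. Sum $4\mu^2L$ over the values $\mu=2^i\mu_0\leq c_1a$, $i\geq0$. This shows that $O(a^2/C_1+c_1a^2)$ ordered pairs span a line with more than $\mu_0$ points. For suitable $C_1$ and $c_1\leq\frac14$ this is at most $a^2/4$. Finally, $a\geq1/c_1\geq4$, so there are at least $3a^2/4$ pairs in all.
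\end{proof}

We also need the Barthe--Forster lemma \cite{Ba,Fo}. We include a proof of the complex version that we use.

\begin{lemma}\label{forster}
Let $N,R$ be positive integers and let $(v_q)_{q\in S}$ be a family of $NR$ nonzero vectors in $\C^R$. Suppose that each subspace of dimension $j$, with $0<j<R$, contains fewer than $Nj$ of them. Then there is an invertible matrix $M$ such that the unit vectors $u_q=Mv_q/\|Mv_q\|$ satisfy
$$\sum_{q\in S}u_qu_q^*=N\cdot{\rm Id}.$$
\end{lemma}

\begin{proof}
For positive definite Hermitian $H$ put
$$\Phi(H)=\sum_{q\in S}\log(v_q^*Hv_q)-N\log\det H.$$
This is invariant under scaling of $H$. Take a sequence of matrices $H$, with eigenvalues $1=\lambda_1\geq\dots\geq\lambda_R$, along which $\Phi$ tends to its infimum. After passing to a subsequence, the eigenvalues converge, and the corresponding orthonormal eigenbases converge to a basis $e_1,\dots,e_R$.

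Let $i(q)$ be the least $i$ with $\langle v_q,e_i\rangle\neq0$. Far enough along the sequence, $v_q^*Hv_q\geq c\lambda_{i(q)}$ for all $q$, with a fixed $c>0$. Let $n_i$ be the number of $q$ with $i(q)\geq i$. The corresponding vectors lie in the span of $e_i,\dots,e_R$, so $n_i\leq N(R-i+1)-1$ for $i\geq2$. Therefore
$$\Phi(H)-|S|\log c\;\geq\;\sum_{i=2}^R\big(N(R-i+1)-n_i\big)\log\frac{\lambda_{i-1}}{\lambda_i}\;\geq\;\log\frac1{\lambda_R}.$$
So $\lambda_R$ stays away from zero, and the sequence converges to a positive definite minimiser $H$. Put $M=H^{1/2}$. For Hermitian $B$, the derivative of $\Phi(M({\rm Id}+\tau B)M)$ vanishes at $\tau=0$. This says that $\sum_q u_q^*Bu_q=N\,{\rm tr}\,B$ for all such $B$, which is the claim.
\end{proof}

\subsection{Cells and their plane sections}\label{cells}
For a finite set $S\subset\C^3$, let $V_j(S)$ be the space of restrictions to $S$ of polynomials of degree at most $j$. Put $h_S(j)=\dim V_j(S)$, with $h_\emptyset(j)=0$. Fix an integer $N\geq8$ and an even integer $D\geq2$. A nonempty set $S$ is called a \emph{cell} if
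$$|S|=Nh_S(D),\qquad\mbox{and}\qquad|A|<Nh_A(D)\;\mbox{ whenever }\;\emptyset\neq A\subsetneq S.$$

\begin{lemma}\label{exist}
Any set of at least $N\binom{D+3}{3}$ points in $\C^3$ contains a cell.
\end{lemma}

\begin{proof}
The whole set satisfies $|S|\geq Nh_S(D)$. Let $S$ be a minimal nonempty subset satisfying this inequality. Then $|S|\geq N>1$, and for $q\in S$ minimality gives $|S|-1<Nh_{S\setminus\{q\}}(D)\leq Nh_S(D)$. Hence $|S|=Nh_S(D)$.
\end{proof}

\begin{lemma}\label{section}
Let $S$ be a cell, $\pi$ a plane and $T=S\cap\pi$. Then
$$h_T(D)\leq\frac{8|S|}{ND}+\frac{4|T|}{N}.$$
\end{lemma}

\begin{proof}
Let $K_j$ consist of the functions in $V_j(S)$ that vanish on $S\setminus T$. For $j\leq D$ one has $K_j\subseteq K_D$, so by the definition of a cell
$$\dim K_j\leq h_S(D)-h_{S\setminus T}(D)\leq\frac{|S|}N-\frac{|S\setminus T|}N=\frac{|T|}N.$$
Multiplication by an equation of $\pi$ maps $V_{j-1}(S)$ to $V_j(S)$. Its kernel is $K_{j-1}$, and its image consists of functions vanishing on $T$. Hence
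$$h_T(j)\leq h_S(j)-h_S(j-1)+\frac{|T|}N,\qquad1\leq j\leq D.$$
Average this over $D/2<j\leq D$. Since $h_T$ is nondecreasing and $h_S(D)=|S|/N$,
$$h_T(D/2)\leq\frac{2|S|}{ND}+\frac{|T|}N.$$

It remains to show that $h_T(D)\leq4h_T(D/2)$. Take affine coordinates $x,y$ on $\pi$, and order the monomials by degree and then lexicographically. Call a monomial \emph{standard} if its restriction to $T$ is not a linear combination of the restrictions of smaller monomials. There are exactly $h_T(j)$ standard monomials of degree at most $j$, and every divisor of a standard monomial is standard. So $x^ay^b\mapsto x^{\lfloor a/2\rfloor}y^{\lfloor b/2\rfloor}$ is an at most four-to-one map from the standard monomials of degree at most $D$ to those of degree at most $D/2$.
\end{proof}

\begin{lemma}\label{cellbound}
Let $S$ be a cell and $\Pi$ a set of $n$ planes, such that any two points of $S$ lie in at most $k$ of them. Then
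$$|I(S,\Pi)|\leq|S|\left(\frac{32n}{ND}+kN\right).$$
\end{lemma}

\begin{proof}
Let $f_1,\dots,f_R$ be a basis of $V_D(S)$, and put $v_q=(f_1(q),\dots,f_R(q))$ for $q\in S$. For every $A\subseteq S$, the vectors $v_q$ with $q\in A$ span a space of dimension $h_A(D)$. As $S$ is a cell, Lemma \ref{forster} applies. It yields unit vectors $u_q$, spanning spaces of the same dimensions, such that
\begin{equation}\label{total}
\sum_{q,q'\in S}|\langle u_q,u_{q'}\rangle|^2=N|S|.
\end{equation}
Suppose that $T=S\cap\pi$ is nonempty. The Gram matrix of $(u_q)_{q\in T}$ has trace $|T|$ and rank $h=h_T(D)$. By the Cauchy--Schwarz inequality, the sum of the squares of its eigenvalues is at least $|T|^2/h\geq4|T|-4h$. Remove the diagonal, and use Lemma \ref{section} and $N\geq8$:
$$\sum_{\substack{q,q'\in T\\ q\neq q'}}|\langle u_q,u_{q'}\rangle|^2\;\geq\;3|T|-4h\;\geq\;|T|-\frac{32|S|}{ND}.$$
The resulting inequality is trivially true for empty $T$ as well. Sum it over $\pi\in\Pi$. Each ordered pair of distinct points occurs at most $k$ times, so by \eqref{total} the left-hand sides add up to at most $kN|S|$.
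\end{proof}

\subsection{Integer matrices of rank four modulo $p$}
In this subsection $d\geq5$ is fixed, the prime $p$ tends to infinity, and implied constants may depend on the fixed parameters. Let $\mathcal M$ be the set of $4\times d$ matrices over $\F_p$, and put $\lambda=p^{1-4/d}$. We use Minkowski's second theorem \cite[Chapter VIII]{Ca}: the successive minima $\lambda_1\leq\dots\leq\lambda_d$ of a lattice $\Lambda\subset\R^d$, in the supremum norm, satisfy
\begin{equation}\label{mink}
\frac{\det\Lambda}{d!}\leq\lambda_1\cdots\lambda_d\leq\det\Lambda.
\end{equation}

\begin{lemma}\label{pair}
Let $\mathcal B\subset\mathcal M$ satisfy $|\mathcal B|=o(|\mathcal M|)$. For large $p$ there are $U,V\in\mathcal M\setminus\mathcal B$ and an integer $d\times d$ matrix $G$, with entries at most $6^d\lambda$ in absolute value, such that $G\equiv U^TV\pmod p$.
\end{lemma}

\begin{proof}
For $U\in\mathcal M$, let $\Lambda_U\subset\Z^d$ be the lattice of vectors congruent modulo $p$ to $U^T\xi$ for some $\xi\in\F_p^4$. If $U$ has rank $4$, then $\det\Lambda_U=p^{d-4}=\lambda^d$.

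For uniformly random $U$ and fixed $\xi\neq0$, the vector $U^T\xi$ is uniform in $\F_p^d$. So $U$ has rank less than $4$ with probability at most $p^{4-d}$. Likewise, each of the at most $(\lambda/2)^d$ nonzero integer vectors of norm at most $\lambda/6$ lies in $\Lambda_U$ with probability at most $p^{4-d}$. Therefore at least half of all $U$ have rank $4$ and satisfy $\lambda_1(\Lambda_U)>\lambda/6$.

For each such $U$, \eqref{mink} gives $\lambda_d(\Lambda_U)\leq6^d\lambda$. Choose $d$ linearly independent vectors of norm at most $6^d\lambda$ in $\Lambda_U$ as the columns of a matrix $G$. Then $G\equiv U^TV$ for some $V=V(U)\in\mathcal M$.

We claim that the map $U\mapsto V(U)$ is $O(1)$-to-one. Since $0<|\det G|\ll p^{d-4}$, the determinant of $G$ is not divisible by $p^{d-3}$. So $G$ has rank at least $4$ modulo $p$, and $V$ has rank $4$. Thus $U$ is determined by $V$ and $G$. The rows of $G$ are $d$ independent vectors of $\Lambda_V$, so $\lambda_d(\Lambda_V)\leq6^d\lambda$, and \eqref{mink} gives $\lambda_1(\Lambda_V)\gg\lambda$. By packing, $\Lambda_V$ has only $O(1)$ vectors of norm at most $6^d\lambda$. Given $V$, this leaves $O(1)$ possibilities for $G$, which proves the claim.

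Hence only $o(|\mathcal M|)$ of the matrices $U$ under consideration have $U\in\mathcal B$ or $V(U)\in\mathcal B$.
\end{proof}

For $\sigma>0$, let $X_\sigma$ be the set of nonzero vectors in $\Z^d$ of supremum norm at most $p^{\sigma/d}$. For large $p$ one has $p^\sigma\leq|X_\sigma|\ll p^\sigma$.

\begin{lemma}\label{generic}
Fix $i\in\{1,2\}$, a real number $0<\sigma<4-i$, and an integer $j$ with $j(4-i-\sigma)>4$. Suppose that $d>3j$. Then all but $o(|\mathcal M|)$ matrices $U\in\mathcal M$ have the following properties: $Ux\neq0$ for all $x\in X_\sigma$, and each $i$-dimensional subspace of $\F_p^4$ contains $Ux$ for at most $(3p^{\sigma/d})^j$ vectors $x\in X_\sigma$.
\end{lemma}

\begin{proof}
Choose $U$ uniformly at random. The first property fails with probability $O(p^{\sigma-4})$.

If $x_1,\dots,x_j\in X_\sigma$ are linearly independent over $\Q$, they have a nonzero $j\times j$ minor of absolute value at most $j!\,p^{j\sigma/d}<p$. So they remain independent modulo $p$, and $Ux_1,\dots,Ux_j$ are independent uniform vectors in $\F_p^4$. There are $O(p^4)$ subspaces of dimension $i$. The probability that some such $j$-tuple is mapped into one of them is therefore
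$$O\left(p^{\sigma j}\cdot p^4\cdot p^{-(4-i)j}\right)=o(1).$$
Outside this event, the vectors of $X_\sigma$ mapped into any given $i$-dimensional subspace span a rational space of dimension less than $j$. That space projects injectively onto some $j$ coordinates, so it contains at most $(2p^{\sigma/d}+1)^j$ vectors of $X_\sigma$.
\end{proof}

\section{Proof of Theorem \ref{main}}
We prove a stronger, self-dual statement. Fix integers $s,t\geq1$. Call a line \emph{heavy} if it contains more than $s$ points of $P$ and lies in more than $t$ planes of $\Pi$. Let $I^*(P,\Pi)$ be the set of incidences $(q,\pi)$ for which there is no heavy line $l$ with $q\in l\subset\pi$.

\begin{startheorem}
For any $m$ points and $n$ planes in $\Pro^3$ with $m\geq n$,
$$|I^*(P,\Pi)|=O\left((mn)^{\frac34}+(mn)^{\frac23}s^{\frac13}+sn+tm+\frac{mn}p\right).$$
If $m\leq n$, the same holds with $t^{1/3}$ in place of $s^{1/3}$.
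\end{startheorem}

Under \eqref{hyp} there are no heavy lines for $s=1$, $t=k$. So this statement implies both \eqref{est} and \eqref{estall}.

\begin{proof}
By duality we may assume $m\geq n$. A heavy line is spanned by two points of $P$, so passing to the algebraic closure of $\F$ changes nothing. Let $c_1,C_1$ be as in Lemma \ref{beck}, and put $C=8(3C_1+2)$. We may assume $1/p\leq1/C$, for otherwise $mn\leq Cmn/p$.

For $q\in P$, let $\Pi_q$ be the set of planes $\pi$ with $(q,\pi)\in I^*(P,\Pi)$, and let $a_q=|\Pi_q|$. We must bound $\sum a_q$, and may ignore the points with $a_q=0$. Call $q$ \emph{degenerate} if some line $l_q$ through $q$ lies in more than $c_1a_q$ planes of $\Pi_q$.

\medskip
\emph{Degenerate points.} Fix one line $l_q$ for each of them. It lies in a plane of $\Pi_q$, so it is not heavy. If it lies in at most $t$ planes of $\Pi$, then $a_q\leq t/c_1$. Such points contribute $O(tm)$.

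For each remaining degenerate point, $l_q$ contains at most $s$ points of $P$. Give a line $l$ the weight $w(l)\leq s$ equal to the number of these points $q$ with $l_q=l$. The total weight is at most $m$, and the points in question contribute at most
$$c_1^{-1}\sum_lw(l)\,|\{\pi\in\Pi:\,l\subset\pi\}|.$$
A generic plane cuts the lines $l$ in distinct points and the planes of $\Pi$ in distinct lines. By Lemma \ref{weights}, the last sum is $O(s^{1/3}(mn)^{2/3}+m+sn+mn/p)$.

\medskip
\emph{Non-degenerate points.} Let $P_r$ be the set of non-degenerate points with $r\leq a_q<2r$. We claim that
\begin{equation}\label{rich}
|P_r|\ll\frac{n^3}{r^4}+\frac{n^2}{r^2}\qquad\mbox{for }\;r\geq C\left(1+\frac np\right).
\end{equation}
Put $w=C_1(1+2r/p)$. Call a triple $(q,\pi,\pi')$ \emph{good} if $q\in P_r$, the planes $\pi,\pi'\in\Pi_q$ are distinct, and the line $\pi\cap\pi'$ lies in at most $w$ planes of $\Pi_q$. The planes through $q$ are the points of a projective plane, whose lines correspond to the lines through $q$. Applying Lemma \ref{beck} there to $\Pi_q$, we see that there are at least $r^2|P_r|/2$ good triples.

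Now fix $\pi\in\Pi$, and let $b_\pi$ be the number of $q\in P_r$ with $\pi\in\Pi_q$. Give a line $l\subset\pi$ the weight
$$\min\big\{\lfloor w\rfloor,\;|\{\pi'\in\Pi:\,\pi'\cap\pi=l\}|\big\}.$$
The total weight is at most $n$. For given $q$ and $l$, the number of good triples $(q,\pi,\pi')$ with $\pi\cap\pi'=l$ is at most the weight of $l$, and it is zero unless $q\in l$. By Lemma \ref{weights}, the number of good triples with second entry $\pi$ is at most
$$3w^{\frac13}(nb_\pi)^{\frac23}+n+b_\pi\left(w+\frac{2n}p\right).$$
Sum over $\pi$, using $\sum b_\pi\leq2r|P_r|$ and H\"older's inequality:
$$\frac{r^2|P_r|}2\leq3w^{\frac13}n\,(2r|P_r|)^{\frac23}+n^2+2r|P_r|\left(w+\frac{2n}p\right).$$
Our assumptions on $r$ and $p$ give $w+2n/p\leq(3C_1+2)r/C=r/8$. So the last term is at most half of the left-hand side, and
$$|P_r|\ll\frac{wn^3}{r^4}+\frac{n^2}{r^2}\ll\frac{n^3}{r^4}+\frac n{pr}\cdot\frac{n^2}{r^2}+\frac{n^2}{r^2}.$$
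Since $n/p\leq r$, this proves \eqref{rich}.

Finally, let $r_0=C(1+n/p)+(n^3/m)^{1/4}$. Apply \eqref{rich} with $r=2^ir_0$ for $i\geq0$, and bound the points with $a_q<r_0$ trivially. The non-degenerate points contribute
$$O\left(mr_0+\frac{n^3}{r_0^3}+\frac{n^2}{r_0}\right)=O\left(m+\frac{mn}p+(mn)^{\frac34}+m^{\frac14}n^{\frac54}\right).$$
As $n\leq m$, the last term is at most $(mn)^{3/4}$.
\end{proof}

\section{Proof of Theorem \ref{zero}}
The examples are given in Section \ref{tight}, and \eqref{exact} follows by combining \eqref{euc} with \eqref{estall}. So it remains to prove \eqref{euc}. The configuration is defined over a finitely generated field, which embeds in $\C$. After choosing a generic plane at infinity, we may assume that the points and planes lie in $\C^3$.

Let $P_{\geq r}$ be the set of points of $P$ lying in at least $r$ planes of $\Pi$. We claim that
\begin{equation}\label{five}
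|P_{\geq r}|\ll\frac{k^2n^3}{r^5}\qquad\mbox{for }\;32k\leq r\leq2\sqrt{kn}.
\end{equation}
Put $N=\lfloor r/(4k)\rfloor\geq8$, and let $D$ be the least even integer with $D\geq64n/(Nr)$. Since $r/(8k)\leq N\leq r/(4k)$ and $r^2\leq4kn$, one has $2\leq D\ll kn/r^2$. If $P_{\geq r}$ contained a cell $S$, Lemma \ref{cellbound} would give
$$r\leq\frac{|I(S,\Pi)|}{|S|}\leq\frac{32n}{ND}+kN\leq\frac r2+\frac r4,$$
which is impossible. By Lemma \ref{exist}, $|P_{\geq r}|<N\binom{D+3}3\ll(r/k)(kn/r^2)^3$. This is \eqref{five}.

Next, let $P'$ be the set of points lying in at least $2\sqrt{kn}$ planes, and put $b_\pi=|P'\cap\pi|$. Hypothesis \eqref{hyp} gives $\sum_\pi b_\pi(b_\pi-1)\leq k|P'|^2$. By the Cauchy--Schwarz inequality,
$$|I(P',\Pi)|\leq n+\sum_\pi\max\{b_\pi-1,0\}\leq n+|P'|\sqrt{kn}\leq n+\tfrac12|I(P',\Pi)|.$$
So $P'$ accounts for at most $2n$ incidences.

Put $r_0=32k+(k^2n^3/m)^{1/5}$, and use \eqref{five} for the values $r=2^ir_0\leq2\sqrt{kn}$, $i\geq0$. We obtain
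$$|I(P,\Pi)|\ll mr_0+\frac{k^2n^3}{r_0^4}+n\ll m^{\frac45}n^{\frac35}k^{\frac25}+km+n.$$
This proves \eqref{euc}. \qed

\section{Proof of Theorem \ref{counter}}
In this section implied constants may depend on $\alpha,\beta$, and $p$ is large. Put $i=2$ if $\alpha<2$, and $i=1$ otherwise. Choose $0<\eta<1$ so that $\alpha'=\alpha+\eta$ and $\beta'=\beta+\eta$ satisfy
$$\alpha'<4-i,\qquad\beta'<2,\qquad\alpha'+\beta'<4.$$
Choose an integer $j$ with $j(4-i-\alpha')>4$ and $j(2-\beta')>4$. Then choose integers $d>6j/\eta$ and $k\geq12/\eta$, and put
$$\gamma=\frac{4-\alpha'-\beta'}d>0,\qquad X=X_{\alpha'},\qquad Y=X_{\beta'}.$$

Apply Lemma \ref{pair}, taking for $\mathcal B$ the union of the exceptional sets in Lemma \ref{generic} for the parameters $(i,\alpha')$ and $(2,\beta')$. We get matrices $U,V,G$. Each $x\in X$ defines a point of $\Pro^3$ with homogeneous coordinates $Ux\neq0$. Each $y\in Y$ defines a plane with covector $Vy\neq0$. Since $3j/d<\eta/2$:
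\begin{itemize}
\item[(a)] each $i$-dimensional subspace of $\F_p^4$ contains $Ux$ for at most $p^{\eta/2}$ vectors $x\in X$;
\item[(b)] each two-dimensional subspace of $\F_p^4$ contains $Vy$ for at most $p^{\eta/2}$ vectors $y\in Y$.
\end{itemize}

We have $(Ux)\cdot(Vy)\equiv x^TGy\pmod p$. So the point and the plane are incident whenever the integer $x^TGy$ is zero. Moreover,
$$|x^TGy|\leq d^26^d\,p^{1-\frac4d}\,p^{\frac{\alpha'+\beta'}d}\ll p^{1-\gamma}.$$
Fix $y\in Y$, and consider the integer vectors $x$ with all coordinates in $[0,p^{\alpha'/d}]$. There are at least $p^{\alpha'}$ of them, so $x^TGy$ takes some value $\gg p^{\alpha'-1+\gamma}$ times. This number tends to infinity, because $\alpha'>1$. Subtracting one of these vectors from the others, we find $\gg p^{\gamma-1}|X|$ vectors $x\in X$ with $x^TGy=0$.

Now let $m=\lfloor p^\alpha\rfloor$ and $n=\lfloor p^\beta\rfloor$. Sample $x_1,\dots,x_m\in X$ and $y_1,\dots,y_n\in Y$ uniformly and independently. Let $Z\leq mn$ be the number of pairs $(a,b)$ with $x_a^TGy_b=0$. Its expectation is $\gg p^{\gamma-1}mn$.

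By (b), a fixed two-dimensional subspace contains $Vy_b$ for more than $k$ indices $b$ with probability at most
$$\left(n\,p^{\frac\eta2-\beta'}\right)^{k+1}\leq p^{-\frac{(k+1)\eta}2}\leq p^{-6}.$$
By (a), the same bound holds for a fixed $i$-dimensional subspace and the vectors $Ux_a$. There are $O(p^4)$ subspaces in all. Hence the event that one of them receives more than $k$ samples has probability $O(p^{-2})$, and contributes $O(p^{-2}mn)$ to the expectation of $Z$. So there is an outcome outside this event with $Z\gg p^{\gamma-1}mn$.

Let $P$ and $\Pi$ be the sets of points $Ux_a$ and planes $Vy_b$ in this outcome. No line lies in more than $k$ planes of $\Pi$. If $\alpha<2$, no line contains more than $k$ points of $P$. Each point and each plane arises from at most $k$ samples, so
$$|I(P,\Pi)|\geq Z/k^2\gg p^{\alpha+\beta-1+\gamma}.$$
The theorem follows with $\delta=\gamma/2$. \qed

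\section{Applications and tightness}
\subsection{On distinct values of bilinear forms}
For $u\in\F^3$ and $S\subset\F^3$, write $u\cdot S=\{u\cdot x:\,x\in S\}$. In characteristic zero, $p$ is to be omitted from the minima below.

\begin{corollary}\label{dots}
Let $S\subset\F^3$ consist of $m$ points. Let $T\subset\F^3$ consist of $\tau$ nonzero, pairwise non-proportional vectors, with at most $k$ in any two-dimensional subspace. If $\tau\geq Ck$ for a sufficiently large absolute constant $C$, then
$$\max_{u\in T}|u\cdot S|\gg\min\left\{(m\tau)^{\frac13},\,(m\tau/k)^{\frac12},\,m,\,p\right\}.$$
In particular, if $S=T$ has $N$ elements and $k=O(N^{2/3})$, then the maximum is $\gg\min\{N^{2/3},p\}$.
\end{corollary}

\begin{proof}
Let $\Delta$ denote the maximum. There are at most $\tau\Delta$ planes $u\cdot x=c$ with $u\in T$ and $c\in u\cdot S$, and they have $m\tau$ incidences with $S$. A plane through two given points has its normal orthogonal to their difference, so \eqref{hyp} holds. By \eqref{estall},
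$$m\tau\ll(m\tau\Delta)^{\frac34}+(m\tau\Delta)^{\frac23}k^{\frac13}+km+\tau\Delta+\frac{m\tau\Delta}p.$$
The term $km$ is absorbed by the left-hand side. The other four terms give the four entries of the minimum.
\end{proof}

The exponent $\frac23$ is best possible. Indeed, if $p=0$ or $p>3L^2$, the primitive integer vectors in $[1,L]^3$ number $\gg L^3$, have at most $L^2$ in any plane, and determine at most $3L^2$ dot products.

\subsection{Tightness of Theorems \ref{main} and \ref{zero}}\label{tight}
The main example below is the lattice construction of Brass and Knauer \cite{BK}, which rests on an idea of B\'ar\'any, Harcos, Pach and Tardos \cite{BHPT}. We adapt it to general $k$.

\begin{proposition}
In each of the following cases there are at most $m$ points and at most $n$ planes that satisfy \eqref{hyp} and attain the stated bound up to an absolute constant:
\begin{itemize}
\item[(i)] the bound \eqref{exact} over $\Q$, for all $m\geq1$ and $2\leq k\leq n$;
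\item[(ii)] the bound \eqref{est} over the algebraic closure of $\F_p$, in the range \eqref{range}.
\end{itemize}
\end{proposition}

\begin{proof}
It suffices to attain each summand separately. Over any infinite field, $n$ planes through one point give $n$ incidences, and $k$ planes through a line with $m$ points give $km$.

(i) Take at most $m$ points and at most $\lfloor n/k\rfloor$ lines in a plane, with $\gg(mn/k)^{2/3}$ incidences, as in the standard examples for the Szemer\'edi--Trotter theorem. Draw $k$ planes, other than the base plane, through each line. This gives $\gg(mn)^{2/3}k^{1/3}$ incidences.

It remains to attain the minimum in \eqref{exact}. It equals
$$J=m^{\frac45}n^{\frac35}\kappa^{\frac25},\qquad\mbox{where}\quad\kappa=\min\left\{k,(n^3/m)^{\frac18}\right\}.$$
Let $c\leq\frac14$ be a small absolute constant. We may assume $J\geq km/c$. Then $(mn)^{3/4}\geq m$, so $\kappa\geq1$. The quantity
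$$L=\frac J{\kappa m}=\left(\frac n{\kappa m^{1/3}}\right)^{\frac35}$$
satisfies $L\geq1/c$ and $L\geq\kappa$. Choose a prime $\ell\in[cL,2cL]$ and put $j=\lceil c\kappa\rceil$. Then $j\leq\ell$, $j\leq\kappa$ and $2j\leq k$.

Consider the $j\ell$ points $(1:x:x^2+i)$ of the projective plane over $\F_\ell$, where $x\in\F_\ell$ and $1\leq i\leq j$. They lie on $j$ parabolas, so at most $2j$ of them are collinear. For each of these points, the integer vectors congruent modulo $\ell$ to a multiple of it form a lattice of determinant $\ell^2$. By Minkowski's theorem this lattice contains a nonzero vector $u$ of supremum norm at most $M=\ell^{2/3}$. Since $M<\ell$, the vector $u$ is nonzero modulo $\ell$. We thus get $j\ell$ pairwise non-proportional integer vectors, at most $k$ of which are orthogonal to any given primitive integer vector.

Let $P=\{1,\dots,\lfloor m^{1/3}\rfloor\}^3$. Let $\Pi$ consist of the planes that meet $P$ and have one of these vectors as a normal. Then \eqref{hyp} holds, and for small $c$
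$$|\Pi|\leq j\ell\cdot3Mm^{\frac13}\leq3(2c)^{\frac53}n\leq n,\qquad|I(P,\Pi)|=j\ell|P|\gg\kappa Lm=J.$$

(ii) An elliptic quadric over $\F_p$ has $p^2+1$ points, no three of them collinear. Take $n$ planes dual to points of it. Each plane contains at least a fraction $1/(p+1)$ of all the points of $\Pro^3$ over $\F_p$. So the $m$ richest of those points give at least $mn/(p+1)$ incidences.

The term $(mn)^{3/4}$ exceeds $mn/p$ only if $mn<p^4$, and we may again assume that it is at least $km/c$. Use the example from (i), in which now $L=\kappa=(n^3/m)^{1/8}$ and $J=(mn)^{3/4}$. Then
$$Mm^{\frac13}\leq(2c)^{\frac23}(mn)^{\frac14}<\frac p3$$
for small $c$, and $M\leq m^{1/3}$ because $n\leq m$. Consequently the following integers are all less than $p$ in absolute value: the coordinates of the points, the $2\times2$ minors formed by two normals, and the numbers $u\cdot(x-x')$ with $u$ a normal and $x,x'\in P$. Reduction modulo $p$ therefore keeps the points distinct and the planes distinct, and does not change the incidence relation.
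\end{proof}

\end{document}
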